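# Uniqueness and nondegeneracy of positive solutions of the classical and fractional Choquard equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $(-\Delta)^s u+u=(I_\alpha*u^p)u^{p-1}$ has exactly one positive solution in $H^s(\mathbb R^d)$ up to translation, and that this solution is nondegenerate. The result holds in every dimension, for every $s\in(0,1]$, every $\alpha\in[0,d)$ and every subcritical $p$. No minimality or Morse index assumption is made. The case $\alpha=0$ extends the theorem of Frank, Lenzmann and Silvestre from ground states to all positive solutions of the fractional nonlinear Schrödinger equation.

## 1. Introduction

Standing waves of the Hartree equation lead to

$$(-\Delta)^s u+u=(I_\alpha*u^p)\,u^{p-1}\quad\text{in }\mathbb R^d. \tag{1.1}$$

Here $I_\alpha=c_I|x|^{\alpha-d}$ is the kernel of $(-\Delta)^{-\alpha/2}$. We allow $\alpha=0$ with $I_0=\delta$, in which case the right side is $u^{2p-1}$. Throughout,

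$$d\ge1,\quad 0<s\le1,\quad 0\le\alpha<d,\quad p>1+\frac\alpha d,\quad (d-2s)p<d+\alpha. \tag{1.2}$$

This is the whole range between the two critical exponents. A *positive solution* is a nonzero nonnegative weak solution in $H^s(\mathbb R^d)$. The linearized operator at $u$ is

$$L_+h=(-\Delta)^sh+h-(p-1)(I_\alpha*u^p)u^{p-2}h-p\,u^{p-1}I_\alpha*(u^{p-1}h).$$

**Theorem 1.** *Assume (1.2).*

*(a) Up to translation, (1.1) has exactly one positive solution $Q$. It is smooth, radial and strictly decreasing.*

*(b) At $Q$, the operator $L_+$ on $L^2(\mathbb R^d)$ has Morse index one, and*
$$\ker L_+=\operatorname{span}\{\partial_1Q,\dots,\partial_dQ\}.$$

Put $\mathcal I(w)=\int(I_\alpha*|w|^p)|w|^p$ and $\sigma=(d(p-1)-\alpha)/s$.

**Corollary 2.** *The optimizers of $\mathcal I(w)\le C\|(-\Delta)^{s/2}w\|_2^{\sigma}\|w\|_2^{2p-\sigma}$ are of the form $cQ(\lambda(x-x_0))$ with $c\in\mathbb C$, $\lambda>0$. If $\sigma<2$, the minimizer of $\frac12\|(-\Delta)^{s/2}w\|_2^2-\frac1{2p}\mathcal I(w)$ at any prescribed mass is unique up to phase and translation.*

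### Previous results

Georgiev and Stefanov [GS] constructed the fixed-mass minimizers and, for $s=1$, classified the spectrally stable ground states. They singled out the identity in Theorem 1(b) as an important problem. For existence and background see [MV1, MV2].

For $(d,s,\alpha,p)=(3,1,2,2)$, uniqueness is due to Lieb [Li] and Ma–Zhao [MZ], and nondegeneracy to Lenzmann [Le] and Wei–Winter [WW]. The strongest results on uniqueness and nondegeneracy known to me are the following.

| Parameters | Solutions covered | Source |
|---|---|---|
| $s=1$, $\alpha=0$ | all positive | Kwong [Kw] |
| $s=1$, $\alpha>0$, $p\ge2$ | all positive | Fan–Li–Zhang [FLZ] |
| $s=1$; $\alpha=2$, or $\alpha>2$ and $p\ge 2$ | all positive | Xia–Zhang–Zhang [XZZ] |
| $s<1$, $\alpha=0$ | Morse index one | Frank–Lenzmann [FL], Frank–Lenzmann–Silvestre [FLS] |
| $s<1$, $\alpha=0$, $d=1$ | all positive | [P1] |
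| $(d,s,\alpha,p)=(3,\frac12,2,2)$ | ground states | Chen–Guo–Wei–Yu [CGWY] |

To my knowledge, Theorem 1 is therefore new in three regimes.

1. For $s=1$ it settles the remaining range $p<2$, $\alpha\notin\{0,2\}$, which is left open in [FLZ, XZZ].
2. For $s<1$ and $\alpha>0$ it settles the whole range. Even for the boson star equation of [CGWY], it passes from ground states to all positive solutions.
3. For $s<1$, $\alpha=0$ and $d\ge2$ it removes the Morse index hypothesis of [FLS].

### Method

Let $u,v$ be two radial solutions. We slide $\lambda$ from $\infty$ to $1$, in the spirit of Berestycki and Nirenberg [BN], and show that $f=v(\lambda x)/u(x)$ stays decreasing in a weak sense: its averages over the balls $B_a$, with respect to $(I_\alpha*u^p)u^p\,dx$, are nonincreasing in $a$.

The main observation is that this order obeys a strong comparison principle for $(-\Delta)^s$ and is preserved by the Riesz term. The corresponding cone is self-dual, so it also gives a Perron–Frobenius argument for the *second* radial eigenfunction. No extension problem, oscillation theorem or continuation in the parameters is needed.

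For $p<2$ the potential $(I_\alpha*u^p)u^{p-2}$ need not be monotone. We show that it is monotone in the averaged sense, by proving that $\log u$ is a convex function of $|x|^2$.

Some ingredients have precedents. The measure above and its associated Markov operators occur in [FLZ, XZZ], where they are combined with pointwise monotonicity. Total positivity of the radial Riesz kernel for $\alpha\ge2$ is used in [XZZ]. Our symmetry proof is a fractional version of the one in [FLZ]. Shape properties in the variable $|x|^2$ are used for other, second-order, problems in [P2, P3].

## 2. Basic properties of positive solutions

Write $A=(-\Delta)^s$, $G=(A+1)^{-1}$, $I=(-\Delta)^{-\alpha/2}$ and $\|w\|^2=\langle(A+1)w,w\rangle$. We identify convolution operators with their kernels, and radial functions with their profiles in $r=|x|$. For $d=1$, radial means even. Put $\mathsf D=r^{-1}\partial_r$ and $q=2dp/(d+\alpha)$. The conditions on $p$ in (1.2) say that $0<1-2/q<2s/d$.

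For a positive solution $u$, set

$$V=Iu^p,\qquad g=Vu^{p-1},\qquad W=g/u,\qquad Y=1/W,\qquad d\mu=ug\,dx .$$

Thus $u=Gg$ and $\mu(\mathbb R^d)=\|u\|^2$. The **sublinear case** is the case $\alpha>0$, $p<2$.

We use the following standard facts. In them $K$ stands for $G$, or for $I$ when $\alpha>0$.

**(K1)** $K=\int_0^\infty e^{t\Delta}k(t)\,dt$ with $k>0$. In particular $K$ is positive, radial and strictly decreasing.

**(K2)** $G$ is subharmonic in $\mathbb R^d\setminus\{0\}$. So is $I$ if $0<\alpha\le2$.

For $G$ with $s<1$, both facts follow from Kato's formula
$$G=\frac{\sin\pi s}{\pi}\int_0^\infty\frac{m^s\,(m-\Delta)^{-1}}{m^{2s}+2m^s\cos\pi s+1}\,dm .$$

**(K3)** $\int G=1$, and $G\in L^n$ if $n\ge1$ and $1-1/n<2s/d$. If $s<1$, then $r^{d+2s}G\to c_G>0$ as $r\to\infty$ [FLS, Appendix C]. If $s=1$, then $G\asymp r^{-(d-1)/2}e^{-r}$ for $r\ge1$.

**(K4)** $|\nabla^nK|\le C_nK$ for $r\ge1$. This is classical for the Bessel and Riesz kernels. For $s<1$ it follows from (K3) and the bound $|\nabla^nG(x)|\le C_n|x|^{-n}G(x/2)$, which holds by (K1).

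**(K5)** For $s<1$, $Aw(x)=\mathrm{p.v.}\int\nu(x-y)(w(x)-w(y))\,dy$ with $\nu=c|x|^{-d-2s}$. Let $j(r,b)=j(b,r)$ be the mean of $\nu(x-y)$ over $|x|=r$, where $|y|=b$. Since $\Delta\nu\ge0$ away from $0$, the function $j(\cdot,b)$ is nondecreasing on $[0,b)$.

Finally, let $y\mapsto y^*$ be the reflection in the boundary of an open half-space $\Sigma$. If $F$ is odd under this reflection, then

$$KF(x)=\int_\Sigma\big(K(x-y)-K(x-y^*)\big)F(y)\,dy, \tag{2.1}$$

and the kernel is strictly positive for $x,y\in\Sigma$.

**Lemma 2.1.** *The functions $u$ and $V$ are bounded, continuous and positive. After a translation, they are radial and nonincreasing.*

*Proof.* Suppose $u\in L^{1/\tau}$ with $0<\tau\le1/q$ and $p\tau\neq\alpha/d$. The Hardy–Littlewood–Sobolev (HLS) and Hölder inequalities give $g\in L^{1/\tau_1}$, where $\tau_1=(p\tau-\alpha/d)_++(p-1)\tau$. The difference $\tau_1-\tau$ is convex in $\tau$, so it is at most $1-2/q<2s/d$.

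By (K3) and Young's inequality, $u=Gg$ therefore lets us lower $\tau$ by a fixed amount. After finitely many steps $u,V\in L^\infty$. Then $u$ is positive and uniformly continuous, so it tends to $0$ at infinity, and $V$ is positive and continuous.

The operator $W^{1/2}GW^{1/2}$ has a positive symmetric kernel and fixes $W^{1/2}u$. By the Schur test its norm is at most $1$. Hence

$$\int W\phi^2\le\|\phi\|^2\qquad(\phi\in H^s). \tag{2.2}$$

Let $\Sigma_t=\{x_1>t\}$, and let a star denote reflection in $\partial\Sigma_t$. Put $w=(u-u^*)_+1_{\Sigma_t}$ and $E_t=\{w>0\}$. Then $w\in H^s$ and
$$\|w\|^2\le\langle(A+1)(u-u^*),w\rangle=\int(g-g^*)w .$$
For $s<1$ this is the standard inequality for antisymmetric functions, obtained by folding the Gagliardo form onto $\Sigma_t$; see [JW].

By (2.1), $V-V^*\le pI(u^{p-1}w)$ in $\Sigma_t$. So on $E_t$,
$$g-g^*\le(p-1)\widetilde Ww+pu^{p-1}I(u^{p-1}w),$$
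where $\widetilde W=W^*$ if $p<2$, and $\widetilde W=W$ if $p\ge2$.

After integration against $w$, the last term contributes at most $C\|u\|_{L^q(E_t)}^{2p-2}\|w\|^2$. The first contributes at most $(p-1)\|w\|^2$ if $p<2$, by (2.2), and at most $C\|V\|_{L^{2d/(d-\alpha)}(E_t)}\|w\|^2$ if $p\ge2$. Thus there is $\delta>0$ such that

$$\int_{E_t}\big(u^q+V^{2d/(d-\alpha)}\big)<\delta\quad\Longrightarrow\quad E_t=\emptyset. \tag{2.3}$$

The integrand is in $L^1(\mathbb R^d)$, so $E_t=\emptyset$ for large $t$. Let $t_0$ be the least number such that $E_t=\emptyset$ for all $t\ge t_0$. It is finite because $u$ is positive and tends to $0$.

At $t_0$ we have $u\le u^*$, $V\le V^*$ and $g\le g^*$ in $\Sigma_{t_0}$. By (2.1), either $u\equiv u^*$, or $u<u^*$ throughout $\Sigma_{t_0}$. In the second case $1_{E_t}\to0$ a.e. as $t\to t_0$, and (2.3) contradicts the choice of $t_0$.

So in every direction $u$ is symmetric about a hyperplane and nonincreasing away from it. All these hyperplanes pass through the barycenter of $\{u>\frac12\max u\}$. This proves the claim for $u$, and the claim for $V$ follows. ∎

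From now on all solutions are centered at the origin. Let $S^n_t$ be the heat semigroup on radial functions in $\mathbb R^n$, and $\Delta_n=\partial_r^2+(n-1)\mathsf D$ its generator. Then $\mathsf DS_t^n=S_t^{n+2}\mathsf D$. With $k$ as in (K1), put
$$K^{(i)}=\int_0^\infty S_t^{d+2i}k(t)\,dt .$$

**Lemma 2.2.** *$W$ is bounded. Each $F\in\{u,u^p,V,g\}$ is smooth, satisfies $|\nabla^nF|\le C_nF$ for all $n$, and has $\mathsf DF<0$ on $[0,\infty)$.*

*Proof.* Let $(K,F)$ be $(G,g)$ or, if $\alpha>0$, $(I,u^p)$. Then

$$\sup_{B_4(x)}F\le C\,KF(x). \tag{2.4}$$

For $|x|\le6$ this is clear. For $|x|>6$, restrict the convolution to the unit ball centered at $(|x|-5)x/|x|$ and use that $F$ is nonincreasing. In particular $g\le Cu$, so $W$ is bounded.

Let $X^\gamma$ be the class of positive functions with $\|F\|_{C^\gamma(B_1(x))}\le CF(x)$ for all $x$. It is closed under products and powers.

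Split $K=K_0+K_1$ with a smooth cutoff, so that $K_0$ is supported in $B_2$ and $K_1$ vanishes in $B_1$. By (K4), $|\nabla^nK_1(z+y)|\le C_nK(z)$ for $|y|\le1$. So each derivative of $K_1F$ is bounded on $B_1(x)$ by $C\,KF(x)$.

The Fourier transform of $K_0$ is a smooth symbol of negative order. So $K_0$ maps $L^\infty$ to $C^\eta$ and $C^{n\eta}$ to $C^{(n+1)\eta}$, for a small irrational $\eta>0$. With (2.4), induction gives $u,V\in X^{n\eta}$ for every $n$.

Finally, $\mathsf Du=G^{(1)}\mathsf Dg<0$ and, if $\alpha>0$, $\mathsf DV=I^{(1)}\mathsf Du^p<0$. ∎

Put $\beta_1=d+2s$ if $s<1$, and $\beta_1=\infty$ if $s=1$. Put $\beta_2=(d-\alpha)/(2-p)$ in the sublinear case, and $\beta_2=\infty$ otherwise. By (1.2), $\beta:=\min(\beta_1,\beta_2)>d$.

**Lemma 2.3.** *If $\beta=\infty$, then $c_\eta e^{-(1+\eta)r}\le u\le C_\eta e^{-(1-\eta)r}$ for every $\eta>0$. If $\beta<\infty$, then $\ell(u)=\lim_{r\to\infty}r^\beta u$ exists in $(0,\infty)$ and*

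$$\ell(u)=c_1\int u+c_2\,\ell(u)^{p-1}\int u^p. \tag{2.5}$$

*Here $c_1=c_G$ if $\beta=\beta_1$, $c_2=c_I$ if $\beta=\beta_2$, and each constant is zero otherwise.*

*Proof.* Since $u\in L^2$ is nonincreasing, $u\le C\langle x\rangle^{-d/2}$. Suppose $u\le C\langle x\rangle^{-\gamma}$ with $d/2\le\gamma\le d$. Then $V\le C_\eta\langle x\rangle^{\alpha-\min(p\gamma,d)+\eta}$ for all $\eta>0$. Hence $g\le C\langle x\rangle^{-\gamma-\delta}$, where $2\delta=\min((p-1)d-\alpha,\,d-\alpha)>0$. It follows that $u\le C\langle x\rangle^{-\min(\gamma+\delta,\,d+2s)}$.

Iterating, we reach some $\gamma>d$. Thus $\int g=\int u<\infty$, and $r^{d-\alpha}V\to c_I\int u^p$ if $\alpha>0$.

For upper bounds we use $u=(A+1-\eta)^{-1}(g-\eta u)$ with $0<\eta<1$. The kernel of this resolvent is a rescaling of $G$. Outside the sublinear case $W\to0$, so $g-\eta u\le C1_{B_L}$ for some $L$. In the sublinear case Young's inequality gives $g-\eta u\le CV^{1/(2-p)}\le C\langle x\rangle^{-\beta_2}$.

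For lower bounds, $u(r)\ge cG(r+1)$. In the sublinear case $W\le C$ also gives $u\ge c\langle x\rangle^{-\beta_2}$. This proves the lemma for $\beta=\infty$, and shows $u\asymp\langle x\rangle^{-\beta}$ for $\beta<\infty$.

Let $\beta<\infty$, and let $\ell_+$ and $\ell_-$ be the upper and lower limits of $r^\beta u$. We have $r^\beta G\to c_1$ and
$$r^\beta g=\Big(c_2\int u^p+o(1)\Big)(r^\beta u)^{p-1}.$$
Split $\int G(x-y)g(y)\,dy$ into the regions $|y|\le L$, $|x-y|\le L$, and the rest. For large $|x|$, the rest is at most $C|x|^{-\beta}\int_{B_L^c}(G+g)$. Letting $|x|\to\infty$ and then $L\to\infty$, we obtain $\Phi(\ell_-)\le1\le\Phi(\ell_+)$, where
$$\Phi(\ell)=c_1\ell^{-1}\int u+c_2\ell^{p-2}\int u^p .$$
Since $\Phi$ is strictly decreasing, $\ell_-=\ell_+$ and (2.5) holds. ∎

## 3. Functions with decreasing averages

Fix a positive solution $u$ and its measure $\mu$. For radial $f\in L^2_{\rm loc}$ define

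$$M(a)=\mu(B_a),\qquad \bar f(a)=\frac1{M(a)}\int_{B_a}f\,d\mu,\qquad \mathcal Tf=\bar f-f,\qquad \mathcal C=\{f:\mathcal Tf\ge0\}.$$

Let $\mathcal H=L^2_{\rm rad}(\mu)$, and let $\mathcal H_0$ be its subspace of functions with mean zero. We have

$$\bar f'=-\frac{M'}M\,\mathcal Tf, \tag{3.1}$$

$$\int_{B_a}\big(f-\bar f(a)\big)h\,d\mu=\int_{B_a}\mathcal Tf\;\mathcal Th\,d\mu. \tag{3.2}$$

Indeed, both sides of (3.2) vanish as $a\to0$, and by (3.1) they have the same derivative in $a$. For $f,h\in\mathcal H$ we may take $a=\infty$. So $\mathcal T:\mathcal H_0\to\mathcal H$ is an isometry, which is a classical property of Hardy's operator [BHS].

For $0<a<b$ put
$$e_{a,b}=\frac{1_{B_a}}{M(a)}-\frac{1_{B_b\setminus B_a}}{M(b)-M(a)}\in\mathcal H_0 .$$
Then $\mathcal Te_{a,b}$ is a positive multiple of $1_{(a,b)}/M$. Approximation by step functions now gives three facts:

- $\mathcal T$ maps $\mathcal H_0$ onto $\mathcal H$.
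- The cone $\mathcal C_0=\mathcal C\cap\mathcal H_0$ is self-dual in $\mathcal H_0$.
- Nonnegative combinations of the $e_{r_i,r_{i+1}}$, where $0<r_1<\dots<r_n$, are dense in $\mathcal C_0$.

**Lemma 3.1.** *Let $f,h\in\mathcal C$ be bounded and continuous.*

*(a) $f(r)\le\bar f(a)\le f(0)$ whenever $r\ge a$.*

*(b) If $f,h>0$, then $fh\in\mathcal C$, and $f^\gamma\in\mathcal C$ for $\gamma\ge1$.*

*(c) If $0<a\le\infty$ and $\phi\ge0$ is nondecreasing on $[0,a)$, then $\int_{B_a}(f-\bar f(a))\phi\,d\mu\le0$, provided the integral converges absolutely.*

*Proof.* Part (a) follows from (3.1). For (b), (3.2) gives $\overline{fh}\ge\bar f\,\bar h\ge fh$, and Jensen's inequality gives $\overline{f^\gamma}\ge\bar f^\gamma\ge f^\gamma$. For (c), apply (3.2) to $f$ and $\min(\phi,n)\in-\mathcal C$, and let $n\to\infty$. ∎

Define
$$Pf=\frac{G(gf)}u,\qquad Rf=\frac{I(u^pf)}V .$$
These operators preserve positivity, fix constants and are symmetric with respect to $\mu$. So they are contractions on $L^2(\mu)$ and preserve $\mathcal H_0$. They are positive semidefinite because $G$ and $I$ are.

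**Proposition 3.2.** *$P$ and $R$ map $\mathcal C\cap\mathcal H$ into itself.*

*Proof.* It suffices to consider $\mathcal C_0$. We begin with $P$. By self-duality and density, it is enough to show that $\langle e,Pe'\rangle_\mu\ge0$ when $e=e_{a,b}$ and $e'=e_{a',b'}$ come from a common partition. If $e=e'$, this holds because $P\ge0$. Otherwise, by symmetry, we may assume $b\le a'$.

The function $e'$ equals its maximum $c$ throughout $B_{a'}$. By (K2), $G(g(c-e'))$ is nonnegative, radial and subharmonic in $B_{a'}$, so it is nondecreasing there. Since $u$ is decreasing,
$$Pe'=c-\frac{G(g(c-e'))}u$$
is nonincreasing in $B_{a'}$. Hence $\langle e,Pe'\rangle_\mu\ge0$.

The same argument applies to $R$ for $0<\alpha\le2$. For $\alpha=0$, $R$ is the identity.

Let $2<\alpha<d$, and let $k_\alpha(r,b)$ be the mean of $|x-y|^{\alpha-d}$ over $|x|=r$, where $|y|=b$. For $r<b$ it equals $b^{\alpha-d}\,{}_2F_1(\frac{d-\alpha}2,1-\frac\alpha2;\frac d2;\frac{r^2}{b^2})$. Euler's integral turns this into

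$$k_\alpha(r,b)=c\,(rb)^{2-d}\int_0^\infty(r^2-t^2)_+^{\alpha/2-1}(b^2-t^2)_+^{\alpha/2-1}t^{d-\alpha-1}\,dt .$$

Since $z_+^{\alpha/2-1}$ is log-concave, the kernel $(r^2-t^2)_+^{\alpha/2-1}$ has nonnegative $2\times2$ minors. By the Cauchy–Binet formula, so does $k_\alpha$. That is, $k_\alpha(r,t)/k_\alpha(r,a)$ is nonincreasing in $r$ for $t<a$, and nondecreasing for $t>a$.

Let $e=e_{a,b}$ and $0\le c<\max e$. Then $e-c$ is positive in $B_a$ and nonpositive outside. Therefore $I(u^p(e-c))(r)/k_\alpha(r,a)$ is nonincreasing, and $\{r:Re(r)>c\}$ is an initial interval. Thus $(Re)_+$ is nonincreasing.

If $Re(r)>0$, this gives $\overline{Re}(r)\ge Re(r)$. If $Re(r)\le0$, then $Re\le0$ outside $B_r$. As $Re$ has mean zero, $\overline{Re}(r)\ge0\ge Re(r)$. So $Re\in\mathcal C_0$, and density finishes the proof. ∎

## 4. The potential is monotone in the averaged sense

**Proposition 4.1.** *$\mathcal TY(a)<0$ for every $a>0$, and $Y''(0)>0$.*

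Outside the sublinear case, $W$ is either $Vu^{p-2}$ with $p\ge2$, or $u^{2p-2}$. Then $\mathsf DW<0$ by Lemma 2.2, and the proposition follows. For the rest of this section we are in the sublinear case.

**Lemma 4.2.** *$\log u$ is a convex function of $r^2$.*

*Proof.* For positive radial $F$ put
$$\Theta_F=-F\,\mathsf D^2\log F=\frac{(\mathsf DF)^2}F-\mathsf D^2F .$$
We must show $\Theta_u\le0$.

Let $(K,F)$ be $(G,g)$ or $(I,u^p)$, and put $H=S^d_tF$. The bounds of Lemma 2.2 pass to $H$. They give $|\mathsf D^nH|\le C_n\langle r\rangle^{-n}H$, uniformly in $t\ge0$.

Put $y=\mathsf DH/H\le0$. From $\partial_t\mathsf D^nH=\Delta_{d+2n}\mathsf D^nH$ for $n=0,1,2$, we compute
$$(\partial_t-\Delta_{d+4})\Theta_H=4y\,\Theta_H-2H(\partial_ry)^2\le4y\,\Theta_H .$$
Both $\Theta_H$ and $y$ are bounded. Since $y\le0$, the function $S_t^{d+4}\Theta_F^+$ is a supersolution. The parabolic maximum principle in $\mathbb R^{d+4}$ gives $\Theta_H\le S_t^{d+4}\Theta_F^+$. By Cauchy–Schwarz, $\Theta_{KF}\le\int\Theta_H\,k(t)\,dt$. Hence

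$$\Theta_{KF}\le K^{(2)}\Theta_F^+. \tag{4.1}$$

In terms of the modified Bessel function $\mathsf I$,
$$S^n_t\phi(r)=\frac{r^{1-n/2}}{2t}\int_0^\infty e^{-(r^2+b^2)/4t}\,\mathsf I_{n/2-1}\Big(\frac{rb}{2t}\Big)\phi(b)\,b^{n/2}\,db .$$
The classical inequality $\mathsf I_{d/2+1}<\mathsf I_{d/2}$ on $(0,\infty)$ shows that $rS_t^{d+4}\phi<S_t^{d+2}(r\phi)$ for bounded $\phi\ge0$, $\phi\not\equiv0$.

Put $\xi_F=r\Theta_F^+$ and $\psi_F=-\mathsf DF>0$. Then (4.1) gives $\xi_{KF}\le K^{(1)}\xi_F$, strictly unless $\xi_F\equiv0$. On the other hand, $\psi_{KF}=K^{(1)}\psi_F$.

Let $N^{(1)}\phi=(p-1)W\phi+pu^{p-1}I^{(1)}(u^{p-1}\phi)$. Since $\Theta_g=(p-1)W\Theta_u+u^{p-1}\Theta_V$ and $\Theta_{u^p}=pu^{p-1}\Theta_u$, we have
$$\xi_g\le N^{(1)}\xi_u,\qquad \psi_g=N^{(1)}\psi_u .$$

The operators $G^{(1)}$ and $N^{(1)}$ have nonnegative kernels and are symmetric for the pairing $(\phi,\psi)=\int_0^\infty\phi\psi\,r^{d+1}dr$. Moreover, $(\xi_u,\psi_g)\le C\mu(\mathbb R^d)<\infty$.

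If $\xi_u\not\equiv0$, then $\xi_g\not\equiv0$, and Tonelli's theorem gives
$$(\xi_u,\psi_g)<(G^{(1)}\xi_g,\psi_g)=(\xi_g,\psi_u)\le(N^{(1)}\xi_u,\psi_u)=(\xi_u,\psi_g).$$
This is a contradiction. ∎

*Proof of Proposition 4.1.* Fix $a>0$. Let $\kappa=-\mathsf D\log u(a)>0$, and let
$$\Gamma(r)=u(a)e^{-\kappa(r^2-a^2)/2}$$
be the Gaussian tangent to $u$ at $r=a$. By Lemma 4.2, $w=u/\Gamma$ satisfies $w\ge1=w(a)$.

Put $U=A\Gamma/\Gamma$. If $s=1$, then $U=d\kappa-\kappa^2r^2$. If $s<1$, the formula $A=c\int_0^\infty(1-e^{t\Delta})t^{-1-s}dt$ gives
$$U=c\int_0^\infty\Big(1-(1+2\kappa t)^{-d/2}\exp\frac{\kappa^2tr^2}{1+2\kappa t}\Big)\frac{dt}{t^{1+s}} .$$
In both cases there is $c=c(d,s)>0$ with

$$U(r)-U(a)\ge c\,\kappa^{1+s}(a^2-r^2)\qquad(r\le a). \tag{4.2}$$

Let $S=Au-wA\Gamma=u(W-1-U)$. We claim that

$$\int_{B_a}uS\ge\frac{S(a)}{u(a)}\int_{B_a}u^2. \tag{4.3}$$

If $s=1$, then $S=-\Gamma^{-1}\operatorname{div}(\Gamma^2\nabla w)$. Since $w'(a)=0\le w''(a)$, we get $\int_{B_a}uS=\int_{B_a}\Gamma^2|\nabla w|^2\ge0$ and $S(a)\le0$.

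If $s<1$, then $S(x)=\mathrm{p.v.}\int\nu(x-y)\Gamma(y)(w(x)-w(y))\,dy$. By (K5), the function
$$T(r)=\int_{|y|>a}j(r,|y|)\,\Gamma(y)(w(y)-1)\,dy$$
is nonnegative and nondecreasing on $[0,a]$. Also $S(a)\le-T(a)$.

In $\int_{B_a}uS$, the part with $y\in B_a$ is nonnegative by symmetrization in $x$ and $y$. In the remaining part we use $w(x)\ge1$. Since $u\ge u(a)$ in $B_a$,
$$\int_{B_a}uS\ge-\int_{B_a}uT\ge-\frac{T(a)}{u(a)}\int_{B_a}u^2 .$$
This proves (4.3).

Combining (4.2) and (4.3),
$$\int_{B_a}u^2\,\big(W-W(a)\big)\ge c\,\kappa^{1+s}\int_{B_a}u^2\,(a^2-r^2).$$
The left side equals $-W(a)M(a)\,\mathcal TY(a)$, so $\mathcal TY(a)<0$. As $a\to0$, $\kappa$ has a positive limit. Taylor expansion then gives $W''(0)<0$, that is, $Y''(0)>0$. ∎

## 5. Uniqueness

Let $u$ and $v$ be centered positive solutions. The objects $\mu,\mathcal C,R,Y$ always refer to $u$. For $\lambda>1$ put
$$v_\lambda(x)=\lambda^{\frac{2s+\alpha}{2p-2}}v(\lambda x),\qquad \varepsilon=\lambda^{2s}-1>0,\qquad f=f_\lambda=\frac{v_\lambda}u .$$
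Then $Av_\lambda+(1+\varepsilon)v_\lambda=(Iv_\lambda^p)v_\lambda^{p-1}$. By Lemmas 2.2 and 2.3, $f$ is smooth and positive, has bounded derivatives, and has a finite limit $f(\infty)$. This limit is zero if $\beta=\infty$, and positive otherwise.

Define $\mathcal Lf=(A(uf)-fAu)/g$. For $s=1$,
$$\mathcal Lf=-\frac{\operatorname{div}(u^2\nabla f)}{ug}.$$
For $s<1$,
$$\mathcal Lf(x)=\frac1{g(x)}\,\mathrm{p.v.}\!\int\nu(x-y)u(y)\big(f(x)-f(y)\big)\,dy .$$
The truncations of the last integral converge uniformly in $x$. This justifies the symmetrizations below.

The two equations give $\mathcal Lf=f^{p-1}R(f^p)-f(1+\varepsilon Y)$. Set $\theta=p-1$ in the sublinear case and $\theta=0$ otherwise. Then $0\le\theta<1$ and

$$f^{-\theta}\mathcal Lf=Z-f^{1-\theta}(1+\varepsilon Y),\qquad Z:=f^{p-1-\theta}R(f^p). \tag{5.1}$$

**Proposition 5.1 (strong comparison).** *Suppose $\lambda>1$ and $f\in\mathcal C$. Then:*

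*(i) $\mathcal Tf(a)>0$ for all $a\in(0,\infty)$;*

*(ii) $f''(0)<0$;*

*(iii) $f(\infty)<\bar f(\infty)$.*

*Proof.* The function $Z$ equals $R(f^p)$ in the sublinear case, $f^{2p-1}$ if $\alpha=0$, and $f^{p-1}R(f^p)$ with $p-1\ge1$ otherwise. By Lemma 3.1(b) and Proposition 3.2, $Z\in\mathcal C$.

Let $a>0$ and $m=\bar f(a)$. By concavity, $f^{1-\theta}\le m^{1-\theta}+(1-\theta)m^{-\theta}(f-m)$. By (3.2) and Proposition 4.1, $\int_{B_a}(f-m)(1+\varepsilon Y)\,d\mu\le0$. Hence

$$\overline{f^{1-\theta}(1+\varepsilon Y)}\,(a)\le\bar f(a)^{1-\theta}\big(1+\varepsilon\bar Y(a)\big). \tag{5.2}$$

*Proof of (i).* Suppose $f(a)=\bar f(a)=m$. Then $\bar f'(a)=0$ by (3.1), and $a$ is a minimum point of $\mathcal Tf$. So $f'(a)=0$. Also $f\le m$ outside $B_a$.

By (5.1), (5.2) and $Z\in\mathcal C$,

$$\mathcal T(f^{-\theta}\mathcal Lf)(a)\ge-\varepsilon m^{1-\theta}\,\mathcal TY(a)>0. \tag{5.3}$$

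We show that the left side is in fact nonpositive.

If $s=1$, then $f''(a)\le0$, so $\mathcal Lf(a)\ge0$. On the other hand,
$$\int_{B_a}f^{-\theta}\mathcal Lf\,d\mu=-\theta\int_{B_a}u^2f^{-\theta-1}|\nabla f|^2\le0 .$$
This contradicts (5.3).

If $s<1$, put $J(x,y)=j(|x|,|y|)/(g(x)g(y))$. This kernel is symmetric. By (K5) and the monotonicity of $g$, it is nondecreasing in $|x|$ for $|x|<|y|$.

Since $f'(a)=0$, the integral $\mathcal Lf(a)=\int J(a,y)(m-f(y))\,d\mu(y)$ converges absolutely. Its part over $B_a$ is nonnegative by Lemma 3.1(c). Thus

$$\mathcal Lf(a)\ge\int_{B_a^c}J(a,y)\big(m-f(y)\big)\,d\mu(y). \tag{5.4}$$

In $\int_{B_a}f^{-\theta}\mathcal Lf\,d\mu$, the part with $y\in B_a$ is nonpositive by symmetrization, because $t^{-\theta}$ is nonincreasing. So
$$\int_{B_a}f^{-\theta}\mathcal Lf\,d\mu\le\int_{B_a^c}\int_{B_a}J(x,y)\,f(x)^{-\theta}\big(f(x)-f(y)\big)\,d\mu(x)\,d\mu(y).$$
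The double integral converges absolutely, since $f$ is bounded and Lipschitz and $s<1$.

For fixed $y$, the function $t\mapsto t^{1-\theta}-f(y)t^{-\theta}$ is concave and increasing. Its tangent line at $t=m$ gives
$$f(x)^{-\theta}\big(f(x)-f(y)\big)\le m^{-\theta}\big(m-f(y)\big)+c_y\big(f(x)-m\big),\qquad c_y>0 .$$
By Lemma 3.1(c), the second term has nonpositive integral against $J(x,y)\,d\mu(x)$. The first term is nonnegative, and $J(x,y)\le J(a,y)$. With (5.4) we obtain
$$\int_{B_a}f^{-\theta}\mathcal Lf\,d\mu\le M(a)\,m^{-\theta}\mathcal Lf(a).$$
This again contradicts (5.3).

*Proof of (ii).* By Lemma 3.1(a), $f$ and $Z$ attain their maxima at $0$. Suppose $f''(0)=0$, so that $f-f(0)=O(r^4)$. Applying $\Delta$ to (5.1) at the origin gives
$$f(0)^{-\theta}\Delta\mathcal Lf(0)=\Delta Z(0)-\varepsilon f(0)^{1-\theta}\Delta Y(0)<0 .$$

Put $w=f(0)u-v_\lambda$. Then $w\ge0$, $w=O(r^4)$ and $\mathcal Lf=-Aw/g+O(r^4)$. Hence
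$$\Delta\mathcal Lf(0)=\frac{-A\Delta w(0)}{g(0)}+\big(-Aw(0)\big)\,\Delta(1/g)(0),$$
where $\Delta(1/g)(0)\ge0$.

If $s=1$, then $Aw(0)=0$ and $-A\Delta w(0)=\Delta^2w(0)\ge0$. If $s<1$, then
$$-Aw(0)=\int\nu w\ge0,\qquad -A\Delta w(0)=\int\nu\,\Delta w=\int w\,\Delta\nu\ge0 .$$
In the integration by parts, the boundary terms on $|x|=\delta$ are $O(\delta^{2-2s})$. In both cases $\Delta\mathcal Lf(0)\ge0$, a contradiction.

*Proof of (iii).* This is clear if $\beta=\infty$. Let $\beta<\infty$. Since $f\in\mathcal C$, we only need to exclude $f(\infty)=\bar f(\infty)=m$.

Assume this equality and write $\ell=\ell(u)$, so that $r^\beta v_\lambda\to m\ell$. Rescaling (2.5) for $v$ gives
$$(1+\varepsilon)m\ell=c_1\int v_\lambda+c_2(m\ell)^{p-1}\int v_\lambda^p .$$
Lemma 3.1(c) with $\phi=1/g$ gives $\int v_\lambda\le m\int u$. Substituting (2.5) for $\ell$ on the left side, we find that $c_2>0$. So we are in the sublinear case, and

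$$\int v_\lambda^p\ge(1+\varepsilon)\,m^{2-p}\int u^p. \tag{5.5}$$

On the other hand, Lemma 3.1(c) for $f^p$ with $\phi=1/V$ gives
$$\frac{\int v_\lambda^p}{\int u^p}\le\overline{f^p}(\infty)=\bar Z(\infty).$$
Since $f$ is bounded above and below and $u\in L^1$, symmetrization (or integration by parts) gives $\int f^{-\theta}\mathcal Lf\,d\mu\le0$. So (5.1), and (5.2) with $a\to\infty$, yield
$$\bar Z(\infty)\le m^{2-p}\big(1+\varepsilon\bar Y(\infty)\big).$$
But $\bar Y(\infty)=\|u\|_2^2/\|u\|^2<1$. This contradicts (5.5). ∎

**Proof of uniqueness in Theorem 1(a).** Let $\Lambda=\{\lambda>1:f_\lambda\in\mathcal C\}$. This set is closed in $(1,\infty)$, since $f_\lambda$ depends continuously on $\lambda$, uniformly on bounded sets.

*$\Lambda$ is open.* By Lemma 2.3, $\mathcal Tf_\lambda(r)$ is jointly continuous for $(\lambda,r)\in(1,\infty)\times(0,\infty]$. Let $\lambda_0\in\Lambda$. By (ii), there is $\delta>0$ such that $f_\lambda$ is decreasing on $[0,\delta]$ for all $\lambda$ near $\lambda_0$. By (i) and (iii), $\mathcal Tf_\lambda>0$ on $[\delta,\infty]$ for all $\lambda$ near $\lambda_0$.

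*$\Lambda$ is nonempty.* Positive constant factors do not affect membership in $\mathcal C$, so consider $h(r)=v(\lambda r)/u(r)$. Put $a_*=\min(a,1)$. For $\lambda\ge6$ and $\lambda a\ge1$,
$$\bar h(a)\ge\frac1{M(a)}\int_{B_{1/\lambda}}v(\lambda x)g(x)\,dx\ge c\,(\lambda a_*)^{-d}.$$
In the same range, Lemma 2.3 gives $h(a)\le C(\lambda a_*)^{-\gamma}$ with $\gamma=\min(\beta,d+1)>d$. So there is $L$ such that $\mathcal Th(a)>0$ whenever $\lambda\ge L$ and $a\ge L/\lambda$.

For $r\le L/\lambda$, Lemma 2.2 gives $\mathsf D\log h\le-c_L\lambda^2+C$, which is negative for large $\lambda$. Thus all large $\lambda$ belong to $\Lambda$.

It follows that $\Lambda=(1,\infty)$. By Lemma 3.1(a), $f_\lambda\le f_\lambda(0)$ for every $\lambda>1$. Letting $\lambda\to1$ gives $v/u\le v(0)/u(0)$. Exchanging $u$ and $v$ gives the reverse inequality. So $v=cu$ for a constant $c>0$, and (1.1) forces $c=1$. ∎

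## 6. Existence and nondegeneracy

**Existence.** Maximize $\mathcal I(w)$ subject to $\|w\|=1$. By the Riesz and Pólya–Szegő inequalities (see [GS, Proposition 1] for $s<1$), there is a maximizing sequence of nonnegative, radial, nonincreasing functions. These satisfy $w\le Cr^{-d/2}$, so by Rellich's theorem they are precompact in $L^q$.

By HLS, $\mathcal I$ is continuous on $L^q$, so a maximizer exists. A multiple of it is a positive solution. This completes the proof of Theorem 1(a), and shows that $u=Q$ maximizes $\mathcal I(w)/\|w\|^{2p}$.

**Morse index.** Write $L_+=A+1-N$ and $B=(p-1)+pR$. Then $N(uf)=gBf$, so
$$0\le\langle Nh,h\rangle\le(2p-1)\int Wh^2 .$$
Since $W$ is bounded, $N$ is bounded on $L^2$, and $L_+$ is self-adjoint with domain $H^{2s}$.

Take the second variation of $\mathcal I(w)/\|w\|^{2p}$ at $u$ along $h\in C_c^\infty$ with $\int gh=0$. By density we obtain

$$\langle Nh,h\rangle\le\|h\|^2\qquad\text{for all }h\in H^s\text{ with }\int gh=0. \tag{6.1}$$

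Since $L_+u=-(2p-2)g$, we have $\langle L_+u,u\rangle<0$. So the Morse index is one.

**Two orthogonality relations.** By Lemma 2.2, $\partial_iu\in\ker L_+$. By Lemmas 2.2 and 2.3,
$$\int|x\cdot\nabla u|^2\le C\int r^2u|u'|\,dx=C'\int ru^2\,dx<\infty .$$
By monotonicity, $x\cdot\nabla u$ and $x\cdot\nabla u^p$ are also in $L^1$. The homogeneity of $A$ and $I$ gives
$$A(x\cdot\nabla u)=x\cdot\nabla Au+2sAu,\qquad x\cdot\nabla V=I(x\cdot\nabla u^p)+\alpha V .$$
Hence $x\cdot\nabla u\in H^{2s}$ and
$$L_+(x\cdot\nabla u)=(2s+\alpha)g-2su .$$
Thus $g$ and $u$ lie in the range of $L_+$, and $\ker L_+$ is orthogonal to both.

**The radial kernel.** Equip $\mathcal H_0$ with the equivalent inner product $[f,h]=\langle Bf,h\rangle_\mu$.

For $f\in\mathcal H_0$, the function $k=uPBf=G(gBf)$ lies in $H^{2s}$ and satisfies $\int gk=0$. Also $\|k\|^2=[f,PBf]$ and $\langle Nk,k\rangle=[PBf,PBf]$. By (6.1) and Cauchy–Schwarz, $PB$ is a contraction on $(\mathcal H_0,[\cdot,\cdot])$.

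Let $h=uf\in\ker L_+$ be radial. Then $f\in\mathcal H_0$ and $f=PBf$. Define $\tilde f\in\mathcal C_0$ by
$$\mathcal T\tilde f=|\mathcal Tf| .$$
Since $\tilde f\pm f\in\mathcal C_0$, Proposition 3.2 gives $PB\tilde f\pm f\in\mathcal C_0$. This means that $PB\tilde f-\tilde f\in\mathcal C_0$.

Also $B\tilde f\in\mathcal C_0$. Self-duality therefore gives $[PB\tilde f,\tilde f]\ge[\tilde f,\tilde f]$. As $PB$ is a contraction, this forces $PB\tilde f=\tilde f$.

Hence $u\tilde f=G(gB\tilde f)$ belongs to $\ker L_+$, so it is orthogonal to $u$. Apply (3.2) to $\tilde f$ and $Y$, and let $a\to\infty$. Since $Y\,d\mu=u^2dx$,
$$0=\int u^2\tilde f\,dx=\int|\mathcal Tf|\;\mathcal TY\,d\mu .$$
By Proposition 4.1, $\mathcal Tf=0$. So $f=0$ and $h=0$.

**The nonradial kernel.** Let $h\in\ker L_+$ be real and orthogonal to every $\partial_iu$. Fix a unit vector $e$, and put $\Sigma=\{x\cdot e>0\}$ and $\psi=-\partial_eu$. The function $k=h-h^*$ is odd under reflection in $\partial\Sigma$, satisfies $k=GNk$, and is orthogonal to $\psi$.

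Suppose $k\ne0$. Since $\psi>0$ in $\Sigma$, $k$ takes both signs there. Let $\tilde k$ be the odd function equal to $|k|$ in $\Sigma$. By (2.1), $GN(\tilde k\pm k)>0$ in $\Sigma$. So $GN\tilde k>\tilde k$ in $\Sigma$.

But $N\psi>0$ in $\Sigma$, and $GN\psi=\psi$ gives $\langle GN\tilde k,N\psi\rangle=\langle\tilde k,N\psi\rangle$. This is a contradiction.

Thus $h$ is invariant under all reflections fixing the origin. It is therefore radial, and hence zero. This proves Theorem 1(b). ∎

**Proof of Corollary 2.** If $w$ is an optimizer, so is $|w|$. Since $0<\sigma<2p$, the Euler–Lagrange equation for $|w|$ becomes (1.1) after a dilation and multiplication by a positive constant. So $|w|=cQ(\lambda(x-x_0))>0$. Equality in $\|A^{1/2}|w|\|_2\le\|A^{1/2}w\|_2$ then forces $w$ to have constant phase.

If $\sigma<2$, minimizing the energy over mass-preserving dilations shows that a fixed-mass minimizer is an optimizer of the inequality. The mass and the unique optimal dilation determine $|c|$ and $\lambda$. ∎
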